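\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\hr}{\hat r}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
\newcommand{\calV}{\mathcal V}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\frG}{\mathfrak G}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

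\title[Static black holes with conical struts]
{Static black holes with conical struts: existence without axial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The static vacuum spacetimes of Bach--Weyl and Israel--Khan contain several black holes on a line, kept apart by
conical singularities. We remove the restriction to a line. Every embedded, infinitesimally rigid framework in $\R^3$,
with any stress which balances the Newtonian attraction of masses at its joints, is a limit of exact asymptotically flat
static vacuum solutions having a small black hole at each joint and a conical singularity along each bar.
In particular, the number, positions and mass ratios of the black holes can be prescribed arbitrarily, and
if the positions are not collinear the solutions have no continuous spatial symmetry.
\end{abstract}

\maketitle

\section{Introduction}
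Spacetimes containing several black holes at rest have been studied since the first years of general relativity. In vacuum,
with an asymptotically flat end, they cannot be smooth. This is the uniqueness theorem of Israel \cite{I} and of Bunting and
Masood-ul-Alam \cite{BM}; see \cite{BS} for a related statement about material bodies. Something has to hold the black holes
apart, and the classical support is a conical singularity along a curve, called a strut. Bach and Weyl \cite{BW} found
the solution with two black holes and one strut in 1922, and Israel and Khan \cite{IK} extended it to any number of
collinear black holes. The introduction to \cite{LP} surveys the many later uses of these solutions.

The equations in question are
\begin{equation}\label{static}
u \Ric(g) = \nabla^2 u, \qquad \Delta_g u = 0,
\end{equation}
for a Riemannian $3$-manifold $(\Omega,g)$ and a function $u$ which is positive in the interior. They say that
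$-u^2dt^2+g$ is Ricci flat. The horizons are the components of $\del\Omega$, where $u$ vanishes. Near a strut, $g$ is modelled on
\[
dy^2 + dr^2 + \beta^2 r^2 d\theta^2 ,
\]
and one interprets $(1-\beta)/4$ as the tension of the strut \cite{I2}. We use the word strut for either sign of the
tension, although the case $\beta<1$ is usually called a cosmic string.

The solutions just mentioned depend on axial symmetry, which reduces \eqref{static} to the flat Laplace equation and a
quadrature. The struts then appear by themselves, as segments of the axis. Weinstein's rotating solutions
\cite{W} also rely on this symmetry, which forces all of the black holes onto one line. In Newtonian statics, on the other
hand, any finite system of masses can be braced by rods. The problem we address is whether the same is true for black holes.
To our knowledge it has been open even for three black holes at the vertices of a triangle.

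Several neighbouring results are known. Extremally charged black holes can be placed anywhere, since the forces between
them cancel \cite{HH}. Frolov and Fursaev \cite{FF}, and Frolov, Fursaev and Page \cite{FFP}, attach many radial strings to a
single black hole, subject to a balance of forces; these metrics are locally Schwarzschild and are conical at infinity.
Andersson and Schmidt \cite{AS} construct static systems of elastic bodies without symmetry, but also without horizons.
When the cosmological constant is positive, the expansion can take the place of the struts. Following Hintz's gluing
construction \cite{H} of non-static solutions, LeFloch and Rozoy \cite{LR1}, \cite{LR2} and McCormick \cite{Mc} have recently
glued small black holes into static solutions of this kind. The paper \cite{Mc}, which treats any number of black holes
along an axis, is the closest to ours in its treatment of the horizons, and there too the obstruction to gluing is the
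Newtonian force.

Without symmetry the struts must be put in by hand, and this is the main difficulty. Line sources do not fit into the
distributional theory of the Einstein equations \cite{GT}. The position of a strut is an unknown, and the cone angle changes
the exponents in the expansion of the metric along it, so a small tension is not a regular perturbation. It is
known from formal expansions that the extrinsic curvature of a conical singularity enters the metric at order
$r^{1/\beta}$, and that its trace must vanish; see \cite{UHIM}, \cite{BCL} and especially \cite{LM}.
There is an extensive existence theory for Einstein metrics with such singularities in the K\"ahler case \cite{D}, \cite{JMR},
but it uses the reduction to a scalar equation. We use instead an explicit integral operator, which converts a metric
having a given minimal surface into a metric with a cone angle along that surface, and changes the Ricci tensor only slightly.

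Our main theorem is formulated in \S 3. Roughly, it says the following. Place masses $\e m_a$ at the
joints of a rigid framework, and let $\e^2\tau_e$ be tensions in the bars which keep them in Newtonian equilibrium. If $\e$ is
small, then \eqref{static} has an asymptotically flat solution with a nondegenerate horizon around each joint and
with cone angles
\[
2\pi\beta_e = 2\pi\big(1-4\e^2\tau_e + o(\e^2)\big)
\]
along the bars. Every finite set of points carries a framework to which this applies.

The construction is perturbative: the black holes are small compared with the distances between them. We do not discuss
uniqueness, and we obtain only the first terms of the expansion of the metric along the struts.

\section{A review of static metrics and frameworks}
This section fixes notation and specifies what we mean by a horizon, a strut and a rigid framework.

\medskip

\noindent{\bf Static metrics.} Let $\Omega$ be the complement in $\R^3_z$ of $N$ open balls with disjoint closures. A tensor on
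$\R_t\times\Omega^\circ$ is \emph{static} if it is invariant under translations and reflections of $t$. A static
Riemannian metric can be written as
\[
G = u^2dt^2+g = e^{2U}dt^2+e^{-2U}q ,
\]
and \eqref{static} is equivalent to $\Ric(G)=0$. Put $\calE = \Ric(q)-2\,dU\otimes dU$. The formul\ae\ for warped
products and conformal changes give
\begin{equation}\label{reduced}
\Ric(G) = -e^{4U}(\Delta_qU)\,dt^2 + \calE + (\Delta_qU)\,q, \qquad
\Ein(G)|_{T\Omega} = \calE - \tfrac12(\tr_q\calE)\,q,
\end{equation}
where $\Ein$ is the Einstein tensor. If $c$ is a curve in $\Omega$, the area of $\R\times c$ per unit time is the
$q$-length of $c$. Hence $\R\times c$ is minimal precisely when $c$ is a geodesic of $q$.

\medskip

\noindent{\bf Horizons.} Fix a number $\kappa_a>0$ and a collar $[0,s_0)_s\times S^2$ of the $a$-th boundary sphere.
Regarding $(s,\kappa_at)$ as polar coordinates on a disc $D^2$, we may view a static tensor on this collar as an
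$O(2)$-invariant tensor on $(D^2\setminus 0)\times S^2$. \emph{Regularity at the horizon always means regularity on
$D^2\times S^2$.} For a metric which is regular in this sense, $u=0$ and $|du|_g=\kappa_a$ on the boundary sphere, which is
then a nondegenerate horizon of surface gravity $\kappa_a$.

The $\kappa_a$ need not be equal, since these completions are only used locally; compare \cite[\S 2.2]{Mc}. Points of a horizon
count as interior points for elliptic estimates and for the maximum principle. Integrals of static functions are taken
over $\Omega$ with respect to $u\,dV_g$, so the horizons contribute nothing when we integrate by parts.

The basic example is the Schwarzschild metric of mass $m$, given on $|z|\ge m/2$ by
\begin{equation}\label{schw}
U=\log\frac{2|z|-m}{2|z|+m}, \qquad q=\Big(1-\frac{m^2}{4|z|^2}\Big)^2|dz|^2 .
\end{equation}
In terms of $R=|z|+m+m^2/4|z|$ and the distance $s$ to the horizon,
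\[
u^2=1-2m/R,\qquad g=ds^2+R^2g_{S^2},\qquad q=dR^2+R(R-2m)g_{S^2}.
\]
This is a smooth metric on $\R^2\times S^2$, with $\kappa=1/4m$.

\medskip

\noindent{\bf Struts.} Consider finitely many disjoint smooth arcs in $\Omega$, indexed by $e$, with endpoints on $\del\Omega$.
The product of the $e$-th arc with $\R_t$ is a surface $\Sigma_e$, which we require to close up smoothly to a disc at each
of its ends. Write $\Sigma=\bigcup\Sigma_e$. The next definition, a variant of the notion of edge-cone metric in \cite{AL},
will only be used for $\beta_e$ near $1$.

\begin{defn}\label{struts}
A static metric $G$ is an asymptotically flat vacuum with struts of angles $2\pi\beta_e$ along these arcs if:
\begin{enumerate}[i)]
\item $G$ is of class $C^{3,1/2}$ and Ricci flat away from $\Sigma$, horizons included;
\item $\del^j(G-dt^2-|dz|^2)=O(|z|^{-3/4-j})$ as $|z|\to\infty$, for $j\le3$;
\item a neighbourhood of $\Sigma_e$, horizons included, has static product coordinates $y\in\Sigma_e$,
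$x=(r\cos\theta,r\sin\theta)\in\R^2$, in which
\begin{equation}\label{expansion}
G=dr^2+\beta_e^2r^2d\theta^2+\sigma+r^{1/\beta_e}(K_1\cos\theta+K_2\sin\theta)+O(r^{3/2}).
\end{equation}
Here $\beta_e$ is constant, $\sigma$ is a $C^{1,1/2}$ metric on $\Sigma_e$, and $K_1,K_2$ are continuous trace-free
symmetric tensors on $(\Sigma_e,\sigma)$. Moreover, $\del^j(G-dr^2-\beta_e^2r^2d\theta^2)=O(r^{3/4-j})$ for $1\le j\le3$.
\end{enumerate}
\end{defn}

Away from the struts, $g$ and $u$ are then real analytic in harmonic coordinates on $\Omega^\circ$ \cite{MzH}.

\medskip

\noindent{\bf Linearization.} Given a background metric, let $\delta^*$ be the symmetrized covariant derivative on
$1$-forms, and let $\calB k=-\Div k+\frac12d\tr k$ be the Bianchi operator. Primes denote linearizations. Then
\cite[Chapter 1]{Be}
\begin{equation}\label{lin}
\Ric'(k)=\tfrac12\Delta_Lk-\delta^*\calB k,\qquad 2\calB\delta^*=\nabla^*\nabla-\Ric,\qquad \calB\Ric=0,
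\end{equation}
where the Lichnerowicz Laplacian $\Delta_L$ is the sum of $\nabla^*\nabla$ and a curvature term. On a Ricci flat background it
follows that $\calB\Delta_L=\nabla^*\nabla\calB$.

\medskip

\noindent{\bf Frameworks.} A \emph{framework} consists of $N\ge2$ distinct points $p_a\in\R^3$, masses $m_a>0$, and a
connected graph $\Gamma$ with these vertices whose edges, the \emph{bars}, are straight segments. We assume that $\Gamma$ is
embedded: the interior of a bar contains no $p_a$ and meets no other bar. Set
\[
n_{ab}=\frac{p_b-p_a}{|p_b-p_a|},\qquad F_a=\sum_{b\ne a}\frac{m_am_b}{|p_a-p_b|^2}\,n_{ab},\qquad
\Phi(z)=-\sum_a\frac{m_a}{|z-p_a|}.
\]
A \emph{stress} assigns a number $\tau_e=\tau_{ab}=\tau_{ba}$ to each bar $e=\{a,b\}$. Its resultant $\calR\tau\in(\R^3)^N$ is
\[
(\calR\tau)_a=\sum_{b:\,\{a,b\}\in\Gamma}\tau_{ab}\,n_{ab},
\]
and $\tau$ is an \emph{equilibrium stress} if $F+\calR\tau=0$. The orthogonal complement of the range of $\calR$ is the space
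of \emph{flexes}, that is, of those $v\in(\R^3)^N$ with $(v_a-v_b)\cdot n_{ab}=0$ for every bar. A flex is \emph{trivial} if
$v_a=\xi(p_a)$ for some Euclidean Killing field $\xi$.

\begin{defn}
Let $\frG\subset O(3)$ be a finite group, possibly trivial, which preserves $\Gamma$ and the masses.
The framework is $\frG$-rigid if every $\frG$-equivariant flex is trivial.
\end{defn}

When $\frG$ is trivial this is the usual infinitesimal rigidity. The following facts are classical.

\begin{lemma}\label{frame}
A $\frG$-rigid framework has a $\frG$-invariant equilibrium stress. Any $N\ge 2$ distinct points, with any masses, are (after a
translation) the joints of a $\frG$-rigid framework for some $\frG$.
\end{lemma}
\begin{proof}
The orthogonal projection of $F$ onto the flexes is equivariant, hence trivial. But $F$ has zero total force and torque, so it is
orthogonal to the trivial flexes. The projection therefore vanishes, and $F$ lies in the range of $\calR$. Now average over $\frG$.

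For the second statement, translate so that the affine span $A$ of the points is a linear subspace, and let $\frG$ be generated
by the map which is $1$ on $A$ and $-1$ on $A^\perp$. Triangulate the convex hull using exactly the given points as vertices,
and let $\Gamma$ be the $1$-skeleton. An equivariant flex takes values in $A$. On each top-dimensional simplex it is the restriction of a
Killing field of $A$. Two such fields which agree on a common facet are equal, so the flex is trivial.
\end{proof}

\section{The main results and the plan of the proof}

\begin{thm}\label{main}
Let $\tau^0$ be a $\frG$-invariant equilibrium stress on a $\frG$-rigid framework $\Gamma$. For every sufficiently small $\e>0$
there is a $\frG$-invariant asymptotically flat vacuum $u_\e^2dt^2+g_\e$ over
\[
\Omega_\e=\R^3\setminus\textstyle\bigcup_aB(p_a,\e m_a/2),
\]
with struts along $\Gamma\cap\Omega_\e$, which has the following properties as $\e\to0$.
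\begin{enumerate}[i)]
\item The cone angles satisfy $\beta_e=1-4\e^2\tau^0_e+o(\e^2)$.
\item The $a$-th horizon has surface gravity $(1+O(\e))/4\e m_a$. After magnification by $1/\e$ about $p_a$, the solution
converges to the Schwarzschild metric of mass $m_a$, locally uniformly, and locally in $C^3$ away from the struts.
\item In $C^3$ on compact subsets of $\R^3\setminus\Gamma$,
\[
u_\e=1+\e\Phi+O(\e^2),\qquad g_\e=(1-2\e\Phi)|dz|^2+O(\e^2).
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{any}
Let $p_1,\dots,p_N\in\R^3$, $N\ge2$, be distinct and let $m_1,\dots,m_N>0$. For all small $\e$ there is an asymptotically
flat vacuum with struts which has $N$ nondegenerate horizons and satisfies ii) and iii) above. If the $p_a$ are not
collinear, then no nonzero vector field on an open subset of $\Omega_\e^\circ\setminus\Gamma$ preserves both $g_\e$ and $u_\e$.
In particular the solution is not axisymmetric, even locally.
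\end{thm}

For a triangle, for instance, $\beta_{ab}=1+4\e^2m_am_b|p_a-p_b|^{-2}+o(\e^2)$, the same leading value as in the Bach--Weyl
solution for each pair. Theorem~\ref{main} also applies to equal masses joined by the edges of any Platonic solid, since
for the full symmetry group the only equivariant displacements are dilations. The tensions may have both signs, but
they cannot all be nonnegative: pairing $F+\calR\tau^0=0$ with $(p_a)$ gives
\[
\sum_{\{a,b\}\in\Gamma}\tau^0_{ab}\,|p_a-p_b|=-\sum_{a<b}\frac{m_am_b}{|p_a-p_b|}.
\]

The proof has four parts. In \S\ref{background} we superpose Schwarzschild metrics to obtain a smooth metric $\gamma_0$
for which the surfaces $\Sigma_e$ are exactly minimal. In \S\ref{cones} we associate a metric $G(k,\tau)$ with cone angles
$2\pi(1-4\e^2\tau_e)$ to each stress $\tau$ and each small tensor $k$ of class $C^{1,1/2}$. We first add a Lie derivative to
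$k$, so that $\Sigma$ remains minimal, and then apply the integral operator mentioned in the introduction.

We then consider the equation
\begin{equation}\label{gauged}
\Ric(G(k,\tau))+\delta^*\calB k=E(\lambda),\qquad\lambda\in(\R^3)^N,
\end{equation}
where $E(\lambda)$ ranges over a $3N$-dimensional space which accounts for translations of the black holes. The second term is
DeTurck's gauge term \cite{DT}, but it is applied to $k$ rather than to the singular metric. As a result,
the only operator to be inverted is the Lichnerowicz Laplacian of the \emph{smooth} metric $\gamma_0$. This is done in
\S\ref{linear}.

Finally, in \S\ref{solution} we show that $\lambda=8\pi\e^2(F+\calR\tau)+o(\e^2)$, and solve \eqref{gauged} with
$\tau$ chosen so that $\lambda$ is a flex. Rigidity and the Bianchi identity then imply that both $\lambda$ and $\calB k$ vanish.
Removing an approximate cokernel by adjusting the forces along a graph is familiar from Kapouleas's construction of constant mean
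curvature surfaces \cite{K}.

\section{The background metric and the function spaces}\label{background}
From now on we magnify by $1/\e$, so that the black holes have masses $m_a$ and centres $P_a=p_a/\e$. Let
$\rho_a=|z-P_a|$ and $\Omega=\{\rho_a\ge m_a/2\text{ for all }a\}$. Constants, including those implicit in $\lesssim$ and
$O(\cdot)$, are independent of $\e$ unless we say otherwise, and $\e$ is always assumed small.

\subsection{Superposition of Schwarzschild metrics}
Fix a smooth function $0\le\chi\le1$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Choose $d_0>0$ so that the balls
$B(p_a,3d_0)$ are disjoint and each meets only the bars issuing from its centre. Set
\[
\chi_a=\chi(\e\rho_a/d_0),\qquad\psi_a=\chi(\rho_a/m_a).
\]
Let $\rho$ be a smooth $\frG$-invariant function, comparable to $\min_a\rho_a$, which equals $\rho_a$ on the support of
$\chi_a$ and satisfies $|\del^j\rho|\lesssim\rho^{1-j}$.

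Let $(U_a,q_a)$ be the pair \eqref{schw} with mass $m_a$ and centre $P_a$. Put $W_a=\sum_{b\ne a}U_b$ and $w_a=W_a(P_a)$.
On the support of $\chi_a$ we have $|\del^jW_a|\lesssim\e^{1+j}$. Define
\begin{gather*}
U_0=\sum_aU_a-\sum_a\psi_a\,(W_a-w_a),\qquad
q_0=\Big(1-\sum_a\chi_a\frac{m_a^2}{4\rho_a^2}\Big)^2|dz|^2,\\
\gamma_0=e^{2U_0}dt^2+e^{-2U_0}q_0 .
\end{gather*}
Let $\gamma_a=e^{2U_a}dt_a^2+e^{-2U_a}q_a$ be the Schwarzschild metric written in the time variable $t_a=e^{2w_a}t$.
Where $\chi_a=1$,
\begin{equation}\label{near}
e^{2w_a}\gamma_0=e^{2\tilde U}dt_a^2+e^{-2\tilde U}q_a,\qquad\tilde U=U_a+(1-\psi_a)(W_a-w_a).
\end{equation}
Thus $\gamma_0$ is a constant multiple of $\gamma_a$ near the $a$-th horizon. It is smooth there, with
$\kappa_a=e^{2w_a}/4m_a$, and we use this smooth structure throughout. Moreover,
\begin{equation}\label{close}
|\nabla^j(\gamma_0-\gamma_a)|\lesssim\e\rho^{-j}\quad\text{on the support of }\chi_a .
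\end{equation}
Unless otherwise indicated, norms, covariant derivatives and the operators in \eqref{lin} refer to $\gamma_0$.

\begin{lemma}\label{error}
Each $\Sigma_e$ is minimal for $\gamma_0$, and for all $j$,
\[
|\nabla^j\Ric(\gamma_0)|\lesssim\rho^{-j}\min\{\e^2\rho^{-2},\rho^{-4}\}.
\]
\end{lemma}
\begin{proof}
Along a bar, the gradient of the conformal factor of $q_0$ is tangent to the bar. Hence the bars are geodesics of $q_0$.

Where $\rho_a\le2m_a$, the metric \eqref{near} differs from $\gamma_a$ by $O(\e^2)$. Where $2m_a\le\rho_a\le d_0/\e$, we have
$q_0=q_a$ and $U_0=U_a+W_a$. Since the flat Laplacian of $W_a$ is $O(\e^5)$,
\begin{align*}
\calE&=-2(dU_a\otimes dW_a+dW_a\otimes dU_a+dW_a\otimes dW_a)=O(\e^2\rho^{-2}),\\
\Delta_{q_0}U_0&=\Delta_{q_a}W_a=O(\e^5+\e^3\rho^{-2}+\e^2\rho^{-3}).
\end{align*}
In the remaining region $\rho\gtrsim1/\e$, and $q_0-|dz|^2=O(\rho^{-2})$, while $U_0=-\sum m_a/\rho_a+O(\rho^{-3})$. So both $\calE$ and
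$\Delta_{q_0}U_0$ are $O(\rho^{-4})$. Now use \eqref{reduced}. Each derivative gains a factor $\rho^{-1}$ in all of these bounds.
\end{proof}

We shall repeatedly use the following description of the limits of $\gamma_0$. Take sequences $\e_n\to0$ and $z_n\in\Omega$, and
pass to a subsequence. There are two cases.
\begin{enumerate}[(A)]
\item $\rho(z_n)$ is bounded. Then around $z_n$ the metrics converge smoothly to one of the $\gamma_a$.
\item $\rho(z_n)\to\infty$. Then the metrics $\rho(z_n)^{-2}\gamma_0$, centred at $z_n$, converge smoothly to the flat metric on
$\R\times(\R^3\setminus\calP)$, where $\calP$ is finite and nonempty. In the limit $\rho/\rho(z_n)$ is comparable to
$\dist(\cdot,\calP)$. If $\e_n\rho(z_n)\to\infty$, then $\calP$ is a single point.
\end{enumerate}

\subsection{Fermi coordinates}
Parallel transport along a bar gives a static orthonormal frame for the normal bundle of $\Sigma_e$. This frame is also parallel in
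the $t$ direction, because $\nabla_{\del_t}n$ is a multiple of $\del_t$ for any static vector field $n$. It is smooth
at the horizons, where $\gamma_0$ is Schwarzschild. Let $(y,x)\in\Sigma_e\times\R^2$ be the corresponding Fermi coordinates.
We use indices $A,B$ for $y$ and $i,j,l$ for $x$, and write $x=(r\cos\theta,r\sin\theta)$. Since the frame is parallel and $\Sigma_e$ is minimal,
$\gamma=\gamma_0$ satisfies
\begin{equation}\label{normalform}
\begin{gathered}
\gamma_{ij}-\delta_{ij}\text{ and }\gamma_{iA}\text{ vanish on $\Sigma$ together with their first derivatives},\\
\gamma^{AB}\del_i\gamma_{AB}=0\ \text{ on }\Sigma .
\end{gathered}
\end{equation}

Around any point, a ball of radius $c\rho$, rescaled to unit size, has a chart in which $\gamma_0$ is uniformly positive and
bounded with all derivatives, and in which $\Sigma$ is empty or a coordinate plane. We call these \emph{unit charts}.
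(Away from the horizons, $t$ is not taken to be periodic.) For a small fixed $r_0$, the Fermi coordinates are therefore defined, with uniform
bounds in unit charts, on the tubes $\{r\le3r_0\rho(y)\}$, and these tubes are disjoint. Put
\[
\eta_e=\chi\big(r/r_0\rho(y)\big).
\]
Note that $\rho\lesssim1/\e$ on the tubes. We extend $r$ globally as the distance to $\Sigma$, and set $\hr=r/\rho\lesssim1$.

\subsection{Weighted spaces}
For a tensor $T$ defined away from $\Sigma$, let $|T|_j$ be the function whose value at a point is the scale-invariant H\"older norm
\[
\sum_{i\le j}r^i\sup|\nabla^iT|+r^{j+1/2}[\nabla^jT]_{1/2},
\]
taken over the ball of radius $cr$ about that point, with $c$ small and fixed. Let $\calY$ and $\calX$ be the spaces of static
symmetric $2$-tensors, and $\calV$ the space of static vector fields, defined by the norms
\begin{align*}
\|f\|_\calY&=\sup\rho^{11/4}\,\hr^{1/2}\,|f|_1,\\
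\|k\|_\calX&=\sup\rho^{3/4}\big(|k|+\rho|\nabla k|\big)+\|\nabla^2k\|_\calY,\\
\|V\|_\calV&=\sup\rho^{-1/4}|V|+\|\nabla V\|_\calX .
\end{align*}
In a unit chart, two points at distance $d$ can be joined in the complement of $\Sigma$ by a path along which the integral of
$r^{-1/2}$ is $O(d^{1/2})$. Hence elements of $\calX$ extend to be $C^{1,1/2}$ across $\Sigma$, and elements of $\calV$ extend to be $C^{2,1/2}$.
Lemma~\ref{error} gives
\begin{equation}\label{errorY}
\|\Ric(\gamma_0)\|_\calY\lesssim\e^{5/4}.
\end{equation}
We often use that $\hr^{-3/2}$ is integrable in unit charts, uniformly in $\e$.

\begin{lemma}\label{local}
In a unit chart, let $P$ be the sum of $\nabla^*\nabla$ and a smooth endomorphism. Let $j\in\{0,1\}$. Suppose that $|T|\le1$ and
that $PT=f$ as distributions, where $f\in L^1$ and $|f|_j\le r^{j-3/2}$. Then on a smaller ball
\[
\|T\|_{C^{j,1/2}}+\sup r^{1/2}|\nabla^{j+1}T|_1\lesssim1 .
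\]
\end{lemma}
\begin{proof}
The integral of $|f|$ over any ball of radius $s$ is $O(s^{j+5/2})$. The $i$-th derivatives of the kernel of a parametrix for
$P$ are $O(\dist^{-2-i})$. Summing over dyadic shells, the difference of the values of $\del^jT$ at two points a distance $d$ apart is at
most a constant times
\[
d+\sum_{s\le d}s^{1/2}+d\sum_{s\ge d}s^{-1/2}\lesssim d^{1/2}.
\]
This gives the first bound. On a ball of radius $2cr$, subtract from $T$ its Taylor polynomial of degree $j$ at the centre. The
remainder $T_1$ is $O(r^{j+1/2})$, and $|PT_1|_j\lesssim r^{j-3/2}$. The interior Schauder estimates give
$|T_1|_{j+2}\lesssim r^{j+1/2}$, and the second bound follows.
\end{proof}

\section{Metrics with prescribed cone angles}\label{cones}
We now construct the metrics $G(k,\tau)$. The first step is to restore \eqref{normalform} after a perturbation.

\subsection{Adapted tensors}
\begin{defn}
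A tensor $h\in\calX$ is adapted if $h_{ij}$ and $h_{iA}$ vanish on $\Sigma$ together with their first derivatives, and
$\del_i\tr h=0$ on $\Sigma$.
\end{defn}

Regard $h$ as an endomorphism, and write $\gamma_0e^h$ for the metric $\gamma_0(e^h\cdot,\cdot)$. If $h$ is adapted, then
$\gamma=\gamma_0e^h$ satisfies \eqref{normalform}. Indeed, $e^h\del_i-\del_i$ has vanishing $1$-jet on $\Sigma$, which gives the first
condition. The second is then equivalent to $\del_i\log\det\gamma=0$, and $\log\det\gamma=\log\det\gamma_0+\tr h$.

Let $H'(k)$ be the first variation of the mean curvature of $\Sigma$ when $\gamma_0$ is varied in the direction $k$. It is linear in the
$1$-jet of $k$ along $\Sigma$. If $k_{ij}$ and $k_{iA}$ have vanishing $1$-jets there, then $H'(k)_i=-\frac12\del_i\tr k$. Since $\Sigma$ is
minimal, the naturality of the mean curvature gives
\[
H'(\calL_V\gamma_0)=\calJ(V^\perp),
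\]
where $\calJ$ is the Jacobi operator and $V^\perp$ is the normal part of $V|_\Sigma$. We write $\rho^\mu C^{j,1/2}(\Sigma_e)$ for the
static sections whose scale-invariant $C^{j,1/2}$ norms on balls of radius $c\rho$ in $\Sigma_e$ are $O(\rho^\mu)$.

\begin{lemma}\label{jacobi}
The operator $\calJ:\rho^{1/4}C^{2,1/2}(\Sigma_e)\to\rho^{-7/4}C^{0,1/2}(\Sigma_e)$ is invertible, and its inverse is bounded uniformly in $\e$.
\end{lemma}
\begin{proof}
On static sections $\calJ$ is self-adjoint with compact resolvent, so it suffices to prove a uniform a priori estimate.
If there is none, then by the Schauder estimates we find $\e_n\to0$ and normal fields $\phi_n$ such that $\calJ\phi_n\to0$ in
norm, while $\rho^{-1/4}|\phi_n|$ has maximum $1$, attained at a point $z_n$.

In case (A) we obtain in the limit a nonzero static Jacobi field on a plane $\R^2\times\{n\}$ in the Schwarzschild metric, of size $O(\rho^{1/4})$.
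Such a field solves a radial ordinary differential equation and is smooth at the origin, so it is determined by its value there.
Every value is attained by the restriction of an infinitesimal rotation of $S^2$. These restrictions have length proportional to $R$, a contradiction.

In case (B) the rescaled fields converge to a nonzero solution of $\phi''=0$ on an interval or a half-line, bounded by a
multiple of the fourth root of the distance to the boundary. This is also impossible.
\end{proof}

\begin{prop}\label{adapt}
There is a $\frG$-equivariant linear map $V:\calX\to\calV$, bounded uniformly in $\e$, such that $k+\calL_{V(k)}\gamma_0$ is adapted for every $k$.
If $k_n$ is bounded in $\calX$ and converges locally uniformly to $k$, then $V(k_n)\to V(k)$ locally uniformly.
\end{prop}
\begin{proof}
We use a standard extension operator of Whitney type. Suppose that we are given normal derivatives
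$V_j\in\rho^{1/4-j}C^{2-j,1/2}(\Sigma_e)$, $j=0,1,2$, and seek $V\in\calV$ with $\del_x^jV=V_j$ on $\Sigma_e$. Take a radial
$\varphi\in C_0^\infty(\R^2)$ with integral $1$ and vanishing second moments, and in a unit chart put
\[
V(y,x)=\sum_{j=0}^2\frac1{j!}\int V_j(y+ry')[x,\dots,x]\,\varphi(y')\,dy' .
\]
Split $V_j$ into its Taylor polynomial of degree $2-j$ at a point $y_0$ and a remainder. The polynomials contribute a quadratic
polynomial in $(y,x)$ with the required derivatives at $(y_0,0)$. The remainders contribute a term whose derivatives of each order $i$ are
$O(r^{5/2-i})$ where $|y-y_0|\le r$. So $V$ has the required jets and bounds. We use charts on $\Sigma_e$ in which the
symmetries in $t$ act by Euclidean motions, so that $V$ is static. Then we patch with a static partition of unity in $y$, and
multiply by $\eta_e$.

Starting from $h=k$, we now add four Lie derivatives of $\gamma_0$ to $h$ in turn. In each step, the derivatives $V_j$ which are not mentioned
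are zero.

First take $V_0=-\calJ^{-1}H'(h)$. After this step $H'(h)=0$. The later vector fields vanish on $\Sigma$, so they preserve this condition.

Second, a field with $V_0=0$ changes $h_{ij}$ on $\Sigma$ by $\del_iV^j+\del_jV^i$, and $h_{iA}$ by $(\gamma_0)_{AB}\del_iV^B$. Taking
$\del_iV^j=-\frac12h_{ij}$ and $\del_iV^B=-\gamma_0^{AB}h_{iA}$, we arrange that $h_{ij}=h_{iA}=0$ on $\Sigma$.

Third, $(\del_1h_{2A}-\del_2h_{1A})dy^A$ is a static $1$-form in $\rho^{-7/4}C^{0,1/2}(\Sigma_e)$. Integrating along the
bar from its midpoint, we write it as $-2d\vartheta$ with $\vartheta\in\rho^{-3/4}C^{1,1/2}(\Sigma_e)$. The field with
$\del_1V^2=-\del_2V^1=\vartheta$ preserves the conclusion of the second step, and adds $2d\vartheta$ to this form.
Hence $\del_lh_{iA}$ becomes symmetric in $l$ and $i$.

Finally, take
\[
\del_l\del_iV^B=-\gamma_0^{AB}\del_lh_{iA},\qquad
\del_l\del_iV^j=-\tfrac12(\del_lh_{ij}+\del_ih_{lj}-\del_jh_{li}).
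\]
This removes the first normal derivatives of $h_{iA}$ and $h_{ij}$. As $H'(h)=0$, the result is adapted.

Let $V(k)$ be the sum of the four fields. In each step the data $V_j$ lie in the space required for the extension, so $V$ is
uniformly bounded. A bounded sequence in $\calX$ which converges locally uniformly converges in $C^1_{\mathrm{loc}}$, and each step
preserves this kind of convergence. Since the adapted tensors form a $\frG$-invariant subspace, we may average the map $V$ over $\frG$.
\end{proof}

\subsection{Insertion of the cone angle}
Let $h$ be adapted and $\gamma=\gamma_0e^h$. In the tube around $\Sigma_e$, regard $\gamma^T=\gamma_{AB}\,dy^Ady^B$ as a
family of metrics on $\Sigma_e$ depending on $x$. Its Taylor expansion contains a term linear in $x$. If we merely replaced $d\theta^2$ by
$\beta^2d\theta^2$, this term would contribute a multiple of $r^{-1}$ to the Ricci tensor, which is too singular for $\calY$. We therefore
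change its exponent from $1$ to $\nu=1/\beta$. Set
\begin{align*}
\Theta(y,r,\theta)&=\frac{\eta_e}{\pi}\int_0^{2\pi}\gamma^T(y,r,\theta+\phi)\cos\phi\,d\phi,\\
J(y,x)&=(1-\nu)\int_1^\infty s^{-\nu-1}\,\Theta(y,sx)\,ds .
\end{align*}
Thus $\Theta$ is a truncation of the part of $\gamma^T$ in the Fourier modes $e^{\pm i\theta}$, and $J$ is supported in the tube.
Let $\Pi$ be the projection of symmetric tensors on $\Sigma_e$ onto their trace-free parts with respect to $\gamma^T(y,x)$. Define
\begin{equation}\label{cone}
\gamma_\beta=\gamma+(\beta^2-1)\,\eta_e\,r^2d\theta^2+\Pi J .
\end{equation}

\begin{prop}\label{insert}
There is $c_0>0$ such that if $h$ is adapted, $\|h\|_\calX\le1$ and $|\beta-1|\le c_0$, then $\gamma_\beta$ is a static metric which satisfies
Definition~\ref{struts} iii) along $\Sigma_e$ with angle $2\pi\beta$, and
\begin{equation}\label{insertest}
|\gamma_\beta-\gamma|_3\lesssim|\beta-1|,\qquad
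|\Ric(\gamma_\beta)-\Ric(\gamma)|_1\lesssim|\beta-1|\,\rho^{-2}\,\hr^{-1/2}.
\end{equation}
\end{prop}
\begin{proof}
The construction commutes with rescaling, so we work in a unit chart. We write $O_j(r^p)$ for a term $T$ with
$|T|_j\lesssim r^p$. We allow $\beta$ to be \emph{complex}, and take $c_0$ so small that $|\nu-1|\le\frac14$.

Since $\Theta$ vanishes on $\Sigma$, we have $\Theta=O_3(r)$ and $\del^2\Theta=O_1(r^{-1/2})$. For $s\ge1$ it follows that
\[
|\Theta(y,sx)|_3\lesssim sr,\qquad\big|\del_y\del\,[\Theta(y,sx)]\big|_1\lesssim s\,(sr)^{-1/2},
\]
where $\del$ is any coordinate derivative. Also $\Theta(y,sx)=0$ unless $s\lesssim1/r$. As $\operatorname{Re}\nu\ge\frac34$, integration in $s$ gives
\begin{equation}\label{Jest}
|J|_3\lesssim|\beta-1|\,r^{3/4},\qquad\del_y\del J=O_1(r^{-1/2}).
\end{equation}
This proves the first estimate in \eqref{insertest}. In particular $\gamma_\beta$ is nondegenerate if $c_0$ is small, and its Ricci tensor
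is defined by the usual formula. Integration by parts in $s$ shows that $(r\del_r-\nu)J=(\nu-1)\Theta$, or equivalently
\begin{equation}\label{euler}
(r\del_r-\nu)(\Theta+J)=(r\del_r-1)\Theta .
\end{equation}

We claim that
\begin{equation}\label{ricbound}
\Ric(\gamma_\beta)=O_1(r^{-1/2})
\end{equation}
uniformly in $\beta$. This is clear where $r\gtrsim1$, so we may suppose that $\eta_e=1$. Fix $y_0$ and work in the region $|y-y_0|\le r$. By
Taylor's formula at $(y_0,0)$,
\[
\gamma^T=\sigma_0+\ell+x^iK^0_i+O_3(r^{3/2}),\qquad\Theta=x^iK^0_i+O_3(r^{3/2}).
\]
Here $\sigma_0$ and $K_i^0$ have constant coefficients, and $\ell$ is linear in $y-y_0$. By \eqref{normalform}, the $K^0_i$ are trace-free
with respect to $\sigma_0$, and $\gamma-\gamma^T-|dx|^2=O_3(r^{3/2})$. Let $\Pi_0$ be the trace-free projection for $\sigma_0$, so that
$\Pi-\Pi_0=O_3(r)$. Then
\begin{equation}\label{frozen}
\begin{gathered}
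\gamma_\beta=G_*+\ell+\Xi+O_3(r^{3/2}),\\
G_*=dr^2+\beta^2r^2d\theta^2+\sigma_0,\qquad\Xi=\Pi_0(\Theta+J).
\end{gathered}
\end{equation}
The metric $G_*$ is flat and the $dy^A$ are parallel for it. As $\gamma_\beta-G_*=O_3(r^{3/4})$, the nonlinear terms in the expansion
of the Ricci tensor about $G_*$ are $O_1(r^{3/2-2})$. Thus, with all operators taken with respect to $G_*$,
\[
\Ric(\gamma_\beta)=\Ric'(\ell)+\tfrac12\nabla^*\nabla\Xi-\delta^*\calB\,\Xi+O_1(r^{-1/2}).
\]
The first term vanishes because $\nabla^2\ell=0$. Since $\Xi$ is tangential and trace-free,
$\calB\,\Xi=-\sigma_0^{AC}\del_A\Xi_{CB}\,dy^B$, and so $\delta^*\calB\,\Xi=O_1(r^{-1/2})$ by \eqref{Jest}. The same bound holds for the $y$
derivatives in $\nabla^*\nabla\Xi$. On the modes $e^{\pm i\theta}$, the Laplacian of the two-dimensional cone is
$r^{-2}(r\del_r+\nu)(r\del_r-\nu)$. The right side of \eqref{euler} is $O_3(r^{3/2})$, because $r\del_r-1$ annihilates $x^iK^0_i$.
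So this Laplacian maps $\Xi$ to $O_1(r^{-1/2})$, and \eqref{ricbound} follows.

Away from $\Sigma$, the tensor $\Ric(\gamma_\beta)-\Ric(\gamma)$, its first derivatives and their difference quotients are holomorphic in $\beta$ and
vanish at $\beta=1$. The Schwarz lemma and \eqref{ricbound} now give the second estimate in \eqref{insertest}.

Finally let $\beta$ be real. By \eqref{euler}, $\del_r\big(r^{-\nu}(\Theta+J)\big)=O(r^{1/2-\nu})$. Hence $r^{-\nu}(\Theta+J)$ converges uniformly
as $r\to0$, with error $O(r^{3/2-\nu})$. Setting $y=y_0$ in \eqref{frozen}, we obtain \eqref{expansion} with $\sigma=\gamma^T|_{\Sigma_e}$.
The bounds on derivatives also follow from \eqref{frozen}.
\end{proof}

\begin{defn}
Given a small $k\in\calX$ and a stress $\tau$, put $h=k+\calL_{V(k)}\gamma_0$ and $\gamma=\gamma_0e^h$. Then $G(k,\tau)$ is the metric obtained
by making the modification \eqref{cone} in each tube, with $\beta_e=1-4\e^2\tau_e$.
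\end{defn}

This metric is $\frG$-invariant whenever $k$ and $\tau$ are.

\section{Mapping properties of the linearized operators}\label{linear}
We first determine the nullspace of the model operator at a black hole, and then deduce uniform estimates on $\gamma_0$ by the
rescaling argument which is usual in gluing problems.

\subsection{The Schwarzschild model}
On the Schwarzschild metric, the function $(R-m)\,v\cdot z/|z|$ is harmonic for each $v\in\R^3$. Let $X_v$ be its gradient and $Z_v$
its Hessian. Then
\[
\nabla^*\nabla X_v=0,\qquad\tr Z_v=0,\qquad\calB Z_v=0,\qquad\Delta_LZ_v=0 .
\]
Also $X_v=v+O(\rho^{-1})$ and $Z_v=O(\rho^{-2})$, with corresponding bounds for derivatives; in this subsection $\rho=|z|$. If $v\neq0$, then $Z_v$ does
not vanish identically near the horizon, since $u^{-2}Z_v(\del_t,\del_t)=mR^{-2}\,v\cdot z/|z|$.

The absence of static perturbations of a black hole goes back to \cite{RW}, and the axisymmetric case of the next statement
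appears in \cite{Mc}. We give a proof by linearizing the argument of Israel \cite{I}.

\begin{lemma}\label{kernel}
A smooth static solution of $\Delta_Lk=0$ on the Schwarzschild metric $G$ with $k=O(\rho^{-3/4})$ equals $Z_v$ for some $v$.
\end{lemma}
\begin{proof}
Interior estimates give $\nabla^jk=O(\rho^{-3/4-j})$. The form $\calB k$ decays and is annihilated by $\nabla^*\nabla$, so it
vanishes by the maximum principle. Hence $\Ric'(k)=0$. We use dots for variations in the direction $k$.

For a static vacuum metric with $U<0$ and $dU\ne0$, put $W=|dU|_q$ and
\[
Q=\frac{W^{1/2}}{\sinh(-U)}=\frac{2|du|_g^{1/2}}{1-u^2}.
\]
Let $A^\circ$ be the trace-free second fundamental form of the level sets of $U$ with respect to $q$, and $\nabla^T$ the gradient along them.
Bochner's formula and the equations $\calE=0$, $\Delta_qU=0$ give
\[
W\Delta_qW=\tfrac12|\nabla W|^2+2W^4+\tfrac12|\nabla^TW|^2+W^2|A^\circ|^2 .
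\]
Since $\Delta_q\sinh U=W^2\sinh U$, it follows that
\[
\Div_q\big(\sinh^2U\,\nabla Q\big)=\tfrac12\sinh(-U)\,W^{-3/2}\big(\tfrac12|\nabla^TW|^2+W^2|A^\circ|^2\big).
\]
For a general static metric this holds up to terms linear in the Ricci tensor and its derivative, so we may linearize it in the
direction $k$. On the Schwarzschild metric $Q$ is constant, $\nabla^TW$ and $A^\circ$ vanish, and $\sinh^2U=m^2/R(R-2m)$. Therefore
\[
\del_R^2\dot Q+\frac1{R(R-2m)}\Delta_{S^2}\dot Q=0 .
\]
Now $\dot Q=O(R^{1/4})$, and $\dot Q=0$ on the horizon because a smooth variation does not change $\kappa$. Comparison with small
multiples of $\pm(R-2m)$ shows that $\dot Q=0$.

Let $\alpha,\alpha'$ be indices on $S^2$, and define a static vector field $X$ by
\[
2\del_sX^s=k_{ss},\qquad R^2(g_{S^2})_{\alpha\alpha'}\,\del_sX^{\alpha'}=k_{s\alpha}-\del_\alpha X^s,
\]
integrating the first equation from $s=0$ and the second from $s=\infty$. Then $X$ is bounded near the horizon and $\nabla^jX=O(\rho^{1/4-j})$ at
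infinity. The tensor $\tilde k=k-\calL_XG$ decays and satisfies $\tilde k(\del_s,\cdot)=0$. From now on dots refer to $\tilde k$. We still have
$\dot Q=0$, since $Q$ is constant, and this equation reads
\[
\del_s\dot u+\frac{4u\,\del_su}{1-u^2}\,\dot u=0 .
\]
As $\dot u=0$ at $s=0$, we get $\dot u\equiv0$. So $\tilde k$ is a variation $\dot g_s$ of the metrics $g_s=R^2g_{S^2}$ on the spheres.

The variation of the shape operator of these spheres is $\frac12\del_s(g_s^{-1}\dot g_s)$. It is trace-free by the linearization of $\Delta_gu=0$.
It is then divergence-free by the Codazzi equation, since $\nabla^2u$, and hence $\Ric(g)$, has no $s\alpha$ components. A
trace-free, divergence-free symmetric tensor on $S^2$ vanishes. Hence $g_s^{-1}\dot g_s$ is independent of $s$, and since it decays, $\tilde k=0$.

Thus $k=\calL_XG$, and $\calB k=0$ becomes $\nabla^*\nabla X=0$. The horizon has codimension two and $X$ is bounded, so $X$ extends
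smoothly across it. The Cartesian components of $X$ are $O(\rho^{1/4})$ and have flat Laplacian $O(\rho^{-11/4})$, so $X$ tends to a constant
vector $v$ at infinity. By the maximum principle $X=X_v$, and $k=Z_{2v}$.
\end{proof}

\subsection{The Lichnerowicz Laplacian of the background}
Write $X_{a,v}$ and $Z_{a,v}$ for these tensors on $\gamma_a$. By rotational symmetry there are constants $c_a>0$, independent of $\e$, such that
$c_a\int\psi_a\langle Z_{a,v},Z_{a,v'}\rangle=v\cdot v'$, the integral being computed with $\gamma_a$. For $\lambda\in(\R^3)^N$ put
\[
E(\lambda)=\sum_ac_a\psi_aZ_{a,\lambda_a}.
\]

\begin{prop}\label{inverse}
For each $f\in\calY$ there is a unique pair $(k,\lambda)\in\calX\times(\R^3)^N$ such that
\[
\tfrac12\Delta_Lk+f=E(\lambda)
\]
and $k$ is $L^2$-orthogonal to the range of $E$. It satisfies $\|k\|_\calX+|\lambda|\lesssim\|f\|_\calY$, and for $|v|\le1$,
\begin{equation}\label{lambda}
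\lambda_a\cdot v=\int\langle f,\chi_aZ_{a,v}\rangle+O(\e\|f\|_\calY).
\end{equation}
\end{prop}
\begin{proof}
By \eqref{close}, $\Delta_L(\chi_aZ_{a,v})=O(\e\rho^{-3})$. Pairing the equation with $\chi_aZ_{a,v}$ therefore gives \eqref{lambda}, but with
the error $O(\e\|k\|_\calX+\e|\lambda|)$. In particular $|\lambda|\lesssim\|f\|_\calY+\e\|k\|_\calX$. Combining this with Lemma~\ref{local} for $j=1$, we get
\[
\|k\|_\calX+|\lambda|\lesssim\|f\|_\calY+\sup\rho^{3/4}|k| .
\]
If the last term cannot be dropped, there are solutions with $\e_n\to0$, $\|f_n\|_\calY\to0$ and $\sup\rho^{3/4}|k_n|=1$. Then
$\lambda_n\to0$. Choose points $z_n$ where $\rho^{3/4}|k_n|\ge\frac12$. In case (A), a subsequence converges locally uniformly to a nonzero solution
as in Lemma~\ref{kernel} which is orthogonal to every $\psi_aZ_{a,v}$, and this is impossible. In case (B), the rescaled tensors converge to a
nonzero tensor whose components are harmonic on $\R^3\setminus\calP$ and are $O(\dist(\cdot,\calP)^{-3/4})$. The singularities are removable and the
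components decay, which is again impossible. This proves the estimate, and with it \eqref{lambda} and uniqueness.

For existence, fix $\e$. We have added $3N$ unknowns and $3N$ conditions, so it is enough to show that $\Delta_L:\calX\to\calY$ is Fredholm of
index zero. The curvature term is compact, by the Arzel\`a--Ascoli theorem and because it gains a factor $\rho^{-1}\hr^{1/2}$. The operator
$\nabla^*\nabla$ is injective by the maximum principle, and we check that it is surjective. Near infinity it is a small perturbation of the
componentwise Laplacian of $\R^3$, which is invertible on weighted H\"older spaces with decay rate $3/4$. So we may assume that $f$ has
bounded support, and then $f\in L^2$. Hardy's inequality and minimization of $\int\frac12|\nabla k|^2-\langle f,k\rangle$ over static tensors give a
solution which tends to zero at infinity. It is bounded, since $f\in L^3$. Near infinity $|k|$ is subharmonic and $|z|^{-3/4}$ is superharmonic,
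so $k=O(\rho^{-3/4})$. Lemma~\ref{local} shows that $k\in\calX$.
\end{proof}

\subsection{The gauge operator}
For static $1$-forms, put
\[
\mu=\rho^{-3/4}(1+\e\rho)^{-1},\qquad\|\omega\|_*=\sup\mu^{-1}\big(|\omega|+\rho\,\hr^{1/2}|\nabla\omega|_1\big).
\]
Since $\mu\gtrsim\rho^{-7/4}$, this norm is finite for $\omega=\calB k$ with $k\in\calX$.

\begin{prop}\label{gauge}
If $\|\omega\|_*<\infty$, then $\|\omega\|_*\lesssim\sup\mu^{-1}\rho^2\,\hr^{3/2}\,|\calB\delta^*\omega|_0$.
\end{prop}
\begin{proof}
The form $\omega$ is locally bounded and $\nabla\omega=O(r^{-1/2})$, so the boundary terms on small tubes around $\Sigma$ tend to zero. Hence the distribution
$\calB\delta^*\omega$ is the locally integrable form computed away from $\Sigma$. By \eqref{lin} and Lemma~\ref{local} for $j=0$, the estimate holds
with $\sup\mu^{-1}|\omega|$ added on the right.

We remove this term as before. In case (A) the limit is a decaying solution of $\nabla^*\nabla\omega=0$, and vanishes by the maximum principle.
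In case (B) its components are harmonic on $\R^3\setminus\calP$. If $\e_n\rho(z_n)$ is bounded, they are $O(\dist(\cdot,\calP)^{-3/4})$, and vanish.
If $\e_n\rho(z_n)\to\infty$, we may take $\calP=\{0\}$, and they are $O(|z|^{-7/4})$. The bound at $0$ and the decay make them multiples of $|z|^{-1}$, and the rate of
decay then makes them zero.
\end{proof}

\section{Solution of the static vacuum equations}\label{solution}
We now fix $\Gamma$, $\frG$ and $\tau^0$ as in Theorem~\ref{main}. By \eqref{lin}, equation \eqref{gauged} can be written
\begin{equation}\label{S}
\tfrac12\Delta_Lk+S(k,\tau)=E(\lambda),\qquad S(k,\tau)=\Ric(G(k,\tau))-\Ric'(k).
\end{equation}

\subsection{The force on a black hole}
\begin{prop}\label{force}
There is a constant $C_0$ with the following property. For each $M$, if $\e$ is small enough depending on $M$, and if
$\|k\|_\calX\le M\e^{5/4}$ and $|\tau-\tau^0|\le1$, then $\|S(k,\tau)\|_\calY\le C_0\e^{5/4}$. Moreover, uniformly in these $k$ and $\tau$,
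\[
\int\langle S(k,\tau),\chi_aZ_{a,v}\rangle=8\pi\e^2\,(F+\calR\tau)_a\cdot v+o(\e^2).
\]
\end{prop}
\begin{proof}
Write $G=G(k,\tau)$ and $V=V(k)$. Since $\Ric'(\calL_V\gamma_0)=\calL_V\Ric(\gamma_0)$,
\begin{align*}
S={}&\Ric(\gamma_0)+\big[\Ric(G)-\Ric(\gamma)\big]\\
&+\big[\Ric(\gamma)-\Ric(\gamma_0)-\Ric'(h)\big]+\calL_V\Ric(\gamma_0).
\end{align*}
We may assume that $\|h\|_\calX\le1$. By \eqref{errorY}, by Proposition~\ref{insert}, and because $\rho\lesssim1/\e$ on the tubes, the first two terms
have norm $O(\e^{5/4})$ in $\calY$, with a constant independent of $M$. The third is a sum of terms of the types $h*\nabla^2h$,
$\nabla h*\nabla h$ and $\mathrm{Rm}*h*h$, with coefficients depending smoothly on $h$. Its norm is therefore $O(\|h\|_\calX^2)=O(M^2\e^{5/2})$. The last term has norm
$O(\e^2\|k\|_\calX)$ by Lemma~\ref{error}. This proves the first assertion, and shows that the last two terms contribute $o(\e^2)$ to the integral.

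For the first two terms, take any sequence of data with $\e\to0$ along which $\tau$ converges, and call the limit $\tau$ again. After division by
$\e^2$, the integrands are $O(\rho^{-4}\hr^{-1/2})$. We can therefore pass to the limit by dominated convergence, in the coordinates
$(t_a,z-P_a)$.

Let $\Phi_a=-\sum_{b\ne a}m_b/|\cdot-p_b|$ and $L(z)=\nabla\Phi_a(p_a)\cdot(z-P_a)$. Then $\e^{-2}(W_a-w_a)\to L$. By \eqref{near},
$\e^{-2}\Ric(\gamma_0)\to\Ric'_{\gamma_a}(k_0)$, where $k_0$ is the variation of $\gamma_a$ given by $\dot U=(1-\psi_a)L$ and $\dot q=0$.

Next, $\gamma\to\gamma_a$ in $C^3_{\mathrm{loc}}$ away from $\Sigma$, and the Fermi coordinates converge to those of $\gamma_a$. As $\gamma_a$ is invariant
under rotations about each bar at $P_a$, we have $\Theta\to0$, and hence $\e^{-2}J\to0$, in $C^3_{\mathrm{loc}}$ away from $\Sigma$. Thus
\[
\e^{-2}\big[\Ric(G)-\Ric(\gamma)\big]\to\Ric'_{\gamma_a}(k_1),\qquad k_1=-8\sum_{e\ni a}\tau_e\,\eta_e\,r^2d\theta^2 .
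\]

For $i=0,1$ let $T_i=\Ein'_{\gamma_a}(k_i)$. These tensors are divergence-free away from $\Sigma$, and are $O(\rho^{-2}\hr^{-1/2})$. Since
$Z_{a,v}=\nabla X_{a,v}$ is trace-free,
\[
\langle\Ric'(k_i),Z_{a,v}\rangle=\Div\big(T_i(X_{a,v},\cdot)\big).
\]
The flux through a thin tube around $\Sigma$ tends to zero with its radius. So the integral of this expression is the limit of the Euclidean
fluxes $\int T_i(v,\mathbf n)\,dA$ over large dilates of any convex surface enclosing $P_a$, where $\mathbf n$ is the outward normal.

For $T_0$ we use spheres. For large $\rho$ we have $\dot\calE=-2(dU_a\otimes dL+dL\otimes dU_a)$ and $dU_a=m_a\rho^{-2}d\rho+O(\rho^{-4})$. By \eqref{reduced},
\[
T_0(v,\mathbf n)=-2m_a\rho^{-2}\,\nabla\Phi_a(p_a)\cdot v+O(\rho^{-3}).
\]
The flux tends to $-8\pi m_a\nabla\Phi_a(p_a)\cdot v=8\pi F_a\cdot v$.

For $T_1$ we use a convex surface which crosses each tube in a plane perpendicular to its bar; there is one if $r_0$ is small. By scaling and
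dominated convergence, the limit can be computed in flat space. Consider the plane with normal $\mathbf n=n_{ab}$. By rotational symmetry its
contribution is $(v\cdot\mathbf n)\int T_1(\mathbf n,\mathbf n)\,dA$. By the Gauss equation, $-T_1(\mathbf n,\mathbf n)$ is the variation of
the Gauss curvature of the plane. Its metric is $dr^2+b(r)^2d\theta^2$, with $b=r$ and $\dot b=-4\tau_{ab}\,\eta_er$. Hence
\[
\int T_1(\mathbf n,\mathbf n)\,dA=2\pi\int_0^\infty\del_r^2\dot b\,dr=8\pi\tau_{ab}.
\]
The sum over the bars at $P_a$ is $8\pi(\calR\tau)_a\cdot v$.
\end{proof}

\subsection{The gauged equation}
\begin{prop}\label{fixed}
For small $\e$, equation \eqref{gauged} has a $\frG$-invariant solution $(k,\tau,\lambda)$ such that $\|k\|_\calX\lesssim\e^{5/4}$,
$\tau=\tau^0+o(1)$, and $\lambda$ is a trivial flex.
\end{prop}
\begin{proof}
Let $\calR^\dagger$ be the generalized inverse of $\calR$. It vanishes precisely on the flexes, and $\calR^\dagger\calR$ is the orthogonal projection onto its range,
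$(\ker\calR)^\perp$. Let $\calK$ be the set of $\frG$-invariant pairs $(k,\tau)$ with
\[
\|k\|_\calX\le M\e^{5/4},\qquad\tau-\tau^0\in(\ker\calR)^\perp,\qquad|\tau-\tau^0|\le1 .
\]
For $(k,\tau)\in\calK$, let $(\tilde k,\lambda)$ be the solution given by Proposition~\ref{inverse} with $f=S(k,\tau)$. It is invariant, by uniqueness. Put
\[
\tilde\tau=\tau-(8\pi\e^2)^{-1}\calR^\dagger\lambda .
\]
We can fix $M$, in terms of $C_0$ and the constant in Proposition~\ref{inverse}, so that $\|\tilde k\|_\calX\le M\e^{5/4}$. By \eqref{lambda},
Proposition~\ref{force} and the equation $F=-\calR\tau^0$,
\[
\lambda=8\pi\e^2\,\calR(\tau-\tau^0)+o(\e^2).
\]
Hence $\tilde\tau=\tau^0+o(1)$, and $(k,\tau)\mapsto(\tilde k,\tilde\tau)$ maps $\calK$ to itself when $\e$ is small.

Fix such an $\e$, and give $\calK$ the topology of locally uniform convergence. It is then a compact convex subset of a Fr\'echet space. We check that
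the map is continuous. Suppose that $(k_n,\tau_n)\to(k,\tau)$ in $\calK$. By Proposition~\ref{adapt} and interpolation, the corresponding tensors $h_n$, and
hence the metrics $G(k_n,\tau_n)$, converge in $C^3_{\mathrm{loc}}$ away from $\Sigma$. So $S(k_n,\tau_n)\to S(k,\tau)$ pointwise there. The solutions
$(\tilde k_n,\lambda_n)$ are bounded, and every limit point solves the problem in Proposition~\ref{inverse} with $f=S(k,\tau)$. By uniqueness they
converge to $(\tilde k,\lambda)$.

The Schauder--Tychonoff theorem now provides a fixed point. It solves \eqref{S}, and $\calR^\dagger\lambda=0$. Thus $\lambda$ is an
equivariant flex, and it is trivial because $\Gamma$ is $\frG$-rigid.
\end{proof}

\subsection{The Bianchi identity}
It remains to remove at most six components of $\lambda$. They correspond to the total force and torque on the system, and vanish
automatically.

\begin{prop}\label{bianchi}
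For small $\e$, the solution in Proposition~\ref{fixed} has $\lambda=0$ and $\calB k=0$.
\end{prop}
\begin{proof}
Put $G=G(k,\tau)$, $\omega=\calB k$ and $f=\Ric(G)=E(\lambda)-\delta^*\omega$. Since $\e^2\lesssim\e^{5/4}\rho^{-3/4}$ on the tubes, \eqref{insertest} gives
\begin{equation}\label{Gclose}
|G-\gamma_0|_3\lesssim\e^{5/4}\rho^{-3/4}.
\end{equation}
The Bianchi operator $\calB_G$ of $G$ annihilates $f$ away from $\Sigma$, so there
\[
\calB\delta^*\omega=\calB E(\lambda)+(\calB_G-\calB)f .
\]
We have $|f|_1\lesssim(|\lambda|+\|\omega\|_*)\,\mu\rho^{-1}\hr^{-1/2}$, and $|(\calB_G-\calB)f|_0\lesssim\e^{5/4}r^{-1}|f|_1$ by \eqref{Gclose}.
Proposition~\ref{gauge} yields $\|\omega\|_*\lesssim|\lambda|+\e^{5/4}\|\omega\|_*$. Therefore
\begin{equation}\label{omega}
\|\omega\|_*\lesssim|\lambda|,\qquad|f|\lesssim|\lambda|\,\mu\rho^{-1}\hr^{-1/2},
\end{equation}
and it suffices to prove that $\lambda=0$.

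Choose a Euclidean Killing field $\xi$, with coefficients $O(|\lambda|)$, such that $\xi(p_a)=\lambda_a$ for all $a$. Define
\[
X(z)=\xi(\e z)+\sum_a\chi_a\,(X_{a,\lambda_a}-\lambda_a),\qquad T=\tfrac12\calL_X\gamma_0 .
\]
Where $\chi_a=1$, the field $X$ is the sum of $X_{a,\lambda_a}$ and an infinitesimal rotation about $P_a$, which is a Killing field of $\gamma_a$.
Where $\rho\gtrsim1/\e$, the metric $\gamma_0$ is Euclidean up to $O(\rho^{-1})$. Using \eqref{close}, we conclude that
$|X|+\rho|\nabla X|\lesssim|\lambda|(1+\e\rho)$ and
\begin{equation}\label{T}
T=\sum_a\chi_aZ_{a,\lambda_a}+O(\e|\lambda|\rho^{-1}),\qquad\calB T=O(\e|\lambda|\rho^{-2}).
\end{equation}

We claim that
\begin{equation}\label{poho}
\int\langle\Ein(G),\calL_XG\rangle_G=0,
\end{equation}
the integral being taken with respect to $G$. The integrand is twice the divergence of $\Ein(G)(X,\cdot)$, so we examine the fluxes, for fixed $\e$.
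The flux through a tube of radius $r$ around $\Sigma$ is $O(r^{1/2})$. Near infinity $X$ is a Euclidean Killing field, and
\[
\Ein(G)=\Ein'_{\mathrm{flat}}(G-dt^2-|dz|^2)+O(\rho^{-7/2}).
\]
The first term has zero Euclidean flux against $X$ through every large sphere; to see this, extend the perturbation smoothly to the enclosed ball and
apply the divergence theorem there. The remaining flux is $O(\rho^{-7/2}\cdot\rho\cdot\rho^2)$, which tends to zero. This proves \eqref{poho}.

Now replace $G$ by $\gamma_0$ everywhere in \eqref{poho}, except in $f=\Ric(G)$. By \eqref{Gclose} and \eqref{omega}, the error is at most a constant times
\[
\int|f|\;\e^{5/4}\rho^{-3/4}\,r^{-1}\,|\lambda|(1+\e\rho)\lesssim\e^{5/4}|\lambda|^2\int\rho^{-7/2}\,\hr^{-3/2}\lesssim\e^{5/4}|\lambda|^2 .
\]
Hence, with $\widehat T=T-\frac12(\tr T)\gamma_0$,
\[
\int\langle E(\lambda),\widehat T\rangle=\int\langle\delta^*\omega,\widehat T\rangle+O(\e^{5/4}|\lambda|^2).
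\]
By \eqref{T} and the normalization of $E$, the left side is $(1+O(\e))|\lambda|^2$. On the right we may integrate by parts, since $\omega$ is bounded near
$\Sigma$ and $|\omega||T|=O(\rho^{-11/4})$ at infinity. As $-\Div\widehat T=\calB T$,
\[
\Big|\int\langle\delta^*\omega,\widehat T\rangle\Big|=\Big|\int\langle\omega,\calB T\rangle\Big|
\lesssim\e|\lambda|^2\int_0^\infty\frac{d\rho}{\rho^{3/4}(1+\e\rho)}\lesssim\e^{3/4}|\lambda|^2 .
\]
So $|\lambda|^2\lesssim\e^{3/4}|\lambda|^2$, and $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{fixed} and \ref{bianchi}, the metric $G=G(k,\tau)$ is Ricci flat away from $\Sigma$, and
$\beta_e=1-4\e^2\tau^0_e+o(\e^2)$. It is $C^{3,1/2}$ away from $\Sigma$, horizons included, so its surface gravities are $e^{2w_a}/4m_a$, where
$w_a=O(\e)$. Condition ii) of Definition~\ref{struts} follows from \eqref{Gclose}, and condition iii) from Proposition~\ref{insert}.
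By \eqref{Gclose} and \eqref{close}, $G$ converges to $\gamma_a$ near $P_a$. Where $r$ and $\rho$ are comparable to $1/\e$, we have
\[
G=\gamma_0+O(\e^2),\qquad U_0(z)=\e\Phi(\e z)+O(\e^3),\qquad q_0=|dz|^2+O(\e^2),
\]
with three scale-invariant derivatives. The metric $\e^2G$, written in the coordinates $(\e t,\e z)$, has all of the stated properties.
\end{proof}

We end with the application to arbitrary configurations of points.

\begin{proof}[Proof of Theorem~\ref{any}]
Existence follows from Lemma~\ref{frame} and Theorem~\ref{main}. Suppose that, along a sequence $\e\to0$, there are nonzero local Killing fields of $g_\e$
which annihilate $u_\e$. The set $\Omega_\e^\circ\setminus\Gamma$ is connected and the solution is analytic on it, so these fields can be continued
along paths \cite{N}. We thus obtain nonzero Killing fields $\xi_\e$, with $\xi_\e u_\e=0$, on one fixed Euclidean ball whose closure is disjoint from $\Gamma$.

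Normalize the $1$-jet of $\xi_\e$ at the centre of this ball to have length one. Since $\nabla^2\xi_\e=\mathrm{Rm}*\xi_\e$, property iii) shows that a subsequence
converges to a nonzero Euclidean Killing field $\xi$ with $\xi\Phi=0$ on the ball. By analyticity $\xi\Phi=0$ on $\R^3\setminus\{p_1,\dots,p_N\}$, and the leading
singularity at $p_a$ gives $\xi(p_a)=0$. The zeros of a nonzero Euclidean Killing field lie on a line, so the $p_a$ are collinear.
\end{proof}

\end{document}
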